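\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage[margin=23mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\sep}{sep}

\title{A dichotomy for locally rainbow colourings\\ and the hypergraph Erd\H{o}s--Gy\'arf\'as problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Suppose that each vertex of $K_n$ has its own edge-colouring of $K_n$, and that every copy of a graph $H$ is rainbow in the colouring of one of its vertices. Let $g(n,H)$ be the least number of colours with which this is possible. Janzer and Janzer decided whether $g(n,H)$ grows polynomially for all graphs but one, up to isolated vertices. We settle the remaining case, and solve the same problem for all uniform hypergraphs.

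We also prove in full a conjecture of Conlon, Fox, Lee and Sudakov: for all $2\leq r<p$, there is an edge-colouring of $K_n^{(r)}$ with $n^{o(1)}$ colours in which any $p$ vertices span at least $\binom{p-1}{r-1}$ colours.

Both results are instances of a general dichotomy. A fixed pattern of colour repetitions, in any uniformity, needs polynomially many colours to avoid if it comes from an ultrametric, and can be avoided with $n^{o(1)}$ colours otherwise.
\end{abstract}

\section{Introduction}

\subsection{Local rainbow colourings}

The fusion method converts lower bound questions in circuit complexity into questions of extremal combinatorics. The following one comes from the work of Karchmer and Wigderson on span programs.

\begin{problem}[Karchmer and Wigderson \cite{KW93,Wig93}]\label{prob:KW}
How many colours are needed for colourings $c_1,\dots,c_n$ of $\{0,1\}^n$ such that any three distinct vectors are coloured with three different colours by some $c_i$, where $i$ is a coordinate on which they do not all agree?
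\end{problem}

By restricting attention to vectors of weight two, Alon and Ben-Eliezer \cite{AB11} were led to the graph case of the next definition. Its extension to hypergraphs is due to Li, Liu, Sun, Wang and Wei \cite{LLSWW}.

\begin{definition}
Let $H$ be an $r$-uniform hypergraph, where $r\geq 2$. A collection of edge-colourings $f_v$ of $K_n^{(r)}$, one for each vertex $v$, is \emph{$(n,H)$-local} if every copy of $H$ has a vertex $v$ such that $f_v$ is injective on the edges of that copy. We write $g(n,H)$ for the least $k$ for which there is such a collection of $k$-colourings.
\end{definition}

We call a function of $n$ \emph{polynomial} if it is $\Omega(n^b)$ for some $b>0$, and \emph{subpolynomial} if it is $n^{o(1)}$. Alon and Ben-Eliezer determined the graphs for which $g(n,H)$ is bounded, and showed that it is polynomial once $H$ has $13$ edges. Cheng and Xu \cite{CX22} lowered this number to $6$. Janzer and Janzer \cite{JJ} then found graphs for which $g(n,H)$ is unbounded but subpolynomial, and came within one graph of a classification. The exception is $P_3\cup P_1$, the disjoint union of a path with three edges and a single edge.

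\begin{theorem}[Janzer and Janzer \cite{JJ}]\label{thm:JJ}
Let $H$ be a graph which, after deleting its isolated vertices, is not $P_3\cup P_1$. If $H$ has at least five edges, or has four edges and no triangle, then $g(n,H)$ is polynomial. Otherwise it is subpolynomial.
\end{theorem}

They asked what happens for $P_3\cup P_1$. We show that it behaves differently from all other triangle-free graphs with four edges.

\begin{theorem}\label{thm:graphs}
We have $g(n,P_3\cup P_1)=n^{o(1)}$. Hence, for any graph $H$, the function $g(n,H)$ is subpolynomial if $H$ has at most three edges, or has exactly four edges and contains a triangle or $P_3\cup P_1$. In all other cases it is polynomial.
\end{theorem}

Much less was known for hypergraphs. Li, Liu, Sun, Wang and Wei \cite{LLSWW} characterized the bounded case, treated several particular hypergraphs, and showed that $g(n,H)$ is polynomial when $H$ has sufficiently many edges in terms of $r$ (for $r=3$, at least $163$). We give a criterion which decides every case. Recall that a metric $\rho$ is an \emph{ultrametric} if $\rho(x,z)\leq\max\{\rho(x,y),\rho(y,z)\}$ for all $x,y,z$.

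\begin{definition}
Let $\rho$ be an ultrametric on a finite set $W$. For $X\subseteq W$ with $|X|\geq 2$, let $\sep(X)$ be the least distance between two distinct points of $X$. We say that $X$ is \emph{close} to $Y\subseteq W$ if there is a bijection $\sigma\colon X\to Y$ such that
\[
\rho(x,\sigma(x))<\sep(X)\qquad\text{for all }x\in X.
\]
We call such a bijection a \emph{shift}.
\end{definition}

\begin{theorem}\label{thm:hypergraphs}
Let $H$ be an $r$-uniform hypergraph, where $r\geq 2$. Suppose that there is an ultrametric on $V(H)$ in which, for every vertex $v$, there are distinct edges $e,e'$ of $H$ with $e\cup\{v\}$ close to $e'\cup\{v\}$. Then $g(n,H)$ is polynomial. If there is no such ultrametric, then $g(n,H)$ is subpolynomial.
\end{theorem}

Only the relative order of the distances matters, so the criterion is a finite check.

\subsection{The Erd\H{o}s--Gy\'arf\'as function}

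Let $f_r(n,p,q)$ be the least number of colours in an edge-colouring of $K_n^{(r)}$ in which every $p$ vertices span at least $q$ colours. Erd\H{o}s and Gy\'arf\'as \cite{EG97} showed that $f_2(n,p,p)$ is polynomial and asked about $f_2(n,p,p-1)$. After work of Mubayi \cite{Mub98} on $p=4$ and of Eichhorn and Mubayi \cite{EM00} on $p=5$, the question was answered as follows.

\begin{theorem}[Conlon, Fox, Lee and Sudakov \cite{CFLSa}]\label{thm:CFLS}
For each fixed $p\geq 4$, we have $f_2(n,p,p-1)\leq e^{(\log n)^{1-1/(p-2)+o(1)}}$.
\end{theorem}

The same authors \cite{CFLSb} proved that $f_r(n,p,\binom{p-1}{r-1}+1)$ is polynomial, and predicted that this is the exact threshold in every uniformity.

\begin{conjecture}[Conlon, Fox, Lee and Sudakov \cite{CFLSb}; see also \cite{JJ}]\label{conj:CFLS}
If $2\leq r<p$, then $f_r(n,p,\binom{p-1}{r-1})$ is subpolynomial.
\end{conjecture}

Beyond graphs, they verified this for $r=3$ and $p\in\{4,5\}$. Janzer and Janzer \cite{JJ} proved it for $p=r+1$, with the bound $e^{(\log n)^{2/5+o(1)}}$. We prove the whole conjecture, and show that the bound of Theorem~\ref{thm:CFLS} holds in every uniformity.

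\begin{theorem}\label{thm:EG}
For all fixed $2\leq r<p$, we have
\[
f_r\left(n,p,\binom{p-1}{r-1}\right)\leq \exp\Big(O\big((\log n)^{1-1/(p-2)}\log\log n\big)\Big)=n^{o(1)}.
\]
\end{theorem}

\subsection{General colour patterns}

Behind these results is a single colouring, in which all colour repetitions on a small set are explained by an ultrametric.

\begin{theorem}\label{thm:upper}
Fix $p\geq 3$. The subsets of $[n]$ of size between $2$ and $p$ can be coloured with $\exp(O((\log n)^{1-1/p^2}))$ colours so that the following holds. Every $W\subseteq[n]$ with $|W|\leq p$ has an ultrametric in which any two subsets of $W$ of the same colour are close.
\end{theorem}

Conversely, the repetitions which this theorem allows cannot be avoided, even if we colour sequences instead of sets.

\begin{theorem}\label{thm:lower}
For every $p\geq 2$ there is $b>0$ such that the following holds for large $n$. Let $W$ be an ultrametric space with $p$ points, and let $\chi$ colour the sequences of between $2$ and $p$ distinct elements of $[n]$ with at most $n^b$ colours. Then there is an injection $\iota\colon W\to[n]$ such that
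\begin{equation}\label{eq:good}
\chi(\iota x_1,\dots,\iota x_r)=\chi(\iota\sigma x_1,\dots,\iota\sigma x_r)
\end{equation}
for all distinct $x_1,\dots,x_r\in W$, where $r\geq 2$, and every shift $\sigma$ with domain $\{x_1,\dots,x_r\}$.
\end{theorem}

An \emph{$r$-uniform pattern} is a finite set $W$ with a list of pairs of $r$-subsets of $W$. An edge-colouring of $K_n^{(r)}$ \emph{contains} the pattern if some injection $W\to[n]$ sends each listed pair to two edges of the same colour. The two theorems immediately give the following.

\begin{corollary}
Fix $r\geq 2$ and a finite family of $r$-uniform patterns. If one of them has an ultrametric in which all its listed pairs are close, then polynomially many colours are needed for an edge-colouring of $K_n^{(r)}$ containing no member of the family. Otherwise $n^{o(1)}$ colours suffice.
\end{corollary}

The exponent of $\log n$ in Theorem~\ref{thm:upper} has to tend to $1$ as $p$ grows.

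\begin{proposition}\label{prop:tight}
For fixed $p\geq 8$, any colouring with the property in Theorem~\ref{thm:upper} uses at least $\exp(\Omega((\log n)^{1-1/\lfloor p/4\rfloor}))$ colours.
\end{proposition}

Section~\ref{sec:upper} contains the proofs of Theorems~\ref{thm:upper} and~\ref{thm:graphs} and of the upper bound in Theorem~\ref{thm:hypergraphs}. All lower bounds are proved in Section~\ref{sec:lower}. In Section~\ref{sec:EG} we prove Theorem~\ref{thm:EG}, and then find the boundary of polynomial growth for two of its variants, concerning chromatic number and odd colour classes. Section~\ref{sec:concluding} lists what remains open. Throughout, $n$ is large, and implicit constants depend only on the fixed parameters.

\section{Upper bounds}\label{sec:upper}

We start with some facts about closeness. We use freely that in an ultrametric, $\rho(x,y)<\rho(y,z)$ implies $\rho(x,z)=\rho(y,z)$.

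\begin{lemma}\label{lem:basic}
Let $(W,\rho)$ be a finite ultrametric space, and let $u,v$ be distinct points with $\rho(u,v)=\sep(W)$. Let $\pi\colon W\to W\setminus\{v\}$ send $v$ to $u$ and fix all other points.
\begin{enumerate}[label=(\alph*)]
\item A shift from $X$ to $Y$ preserves distances and fixes each point of $X\cap Y$. Closeness is an equivalence relation.
\item A set containing both $u$ and $v$ is close only to itself.
\item If $\sigma$ is a shift from $X$ to $Y\neq X$, then $\pi$ is injective on $X$ and on $Y$, and $\pi x\mapsto\pi\sigma x$ is a shift from $\pi(X)$ to $\pi(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For distinct $x,x'\in X$, both $\rho(x,\sigma x)$ and $\rho(x',\sigma x')$ are less than $\rho(x,x')$, so $\rho(x,x')=\rho(\sigma x,x')=\rho(\sigma x,\sigma x')$. In particular $\sep(X)=\sep(Y)$, and so inverses and compositions of shifts are shifts. If $\sigma x\in X$, then $\rho(x,\sigma x)<\sep(X)$ forces $\sigma x=x$.

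(b) A shift of such a set moves each point by less than $\sep(W)$.

(c) For $w\notin\{u,v\}$ we have $\rho(u,w)\leq\max\{\rho(u,v),\rho(v,w)\}=\rho(v,w)$, and by symmetry equality holds. Thus $\pi$ preserves every distance except $\rho(u,v)$, which it reduces to $0$. By (b), neither $X$ nor $Y$ contains both $u$ and $v$, and the statement follows.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:upper}}

A \emph{pair} is a two-element set, and a function \emph{separates} a pair if it takes different values on its two elements. Our building blocks are Reed--Solomon codes.

\begin{lemma}\label{lem:code}
Let $A$ be a finite non-empty set and $s$ a positive integer. There are functions $\varphi_a$ on $[n]$, for $a\in A$, each taking at most $2|A|n^{1/s}$ values, such that for every pair $P$ there are fewer than $s$ indices $a$ for which $\varphi_a$ does not separate $P$.
\end{lemma}

\begin{proof}
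Choose a power of two $q$ between $|A|n^{1/s}$ and $2|A|n^{1/s}$, and regard $A$ as a subset of $\mathbb F_q$. As $q^s\geq n$, we can assign to the elements $v\in[n]$ distinct polynomials $F_v\in\mathbb F_q[x]$ of degree less than $s$. Put $\varphi_a(v)=F_v(a)$.
\end{proof}

The use of codes is inspired by the grid Ramsey construction in \cite{CFLSb}. There each row receives a random word, and two rows are handled using the small set of positions where their words agree.

Our plan is to give each pair a set of functions whose values can be recorded in $o(\log n)$ bits, so that any $t$ pairs share a function which separates one of them. Each pair announces a type, and each $t$-tuple of types has its own sequence of functions. The $t$ pairs follow this sequence until one of them is separated. Later functions are more expensive to record. However, a pair needs a function only if the preceding one failed to separate it, and a good choice of type makes this rare.

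\begin{lemma}\label{lem:key}
Fix $t\geq 2$. There is $w=O((\log n)^{1-1/(2t)})$ such that each pair $P\subseteq[n]$ can be given a set $\Psi(P)$ of functions on $[n]$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item At most $e^w$ different sets occur as $\Psi(P)$.
\item For every $P$, we have $\prod_{\varphi\in\Psi(P)}|\operatorname{Im}\varphi|\leq e^w$.
\item For any pairs $P_1,\dots,P_t$, not necessarily distinct, some function in $\Psi(P_1)\cap\dots\cap\Psi(P_t)$ separates at least one of them.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=\lceil(\log n)^{1/(2t)}\rceil$. Since $n$ is large, $K>2t^2$. Put $A=[K^2]^t$ and $s_j=K^{2t-j}$ for $0\leq j\leq 2t-1$. For each $1\leq j\leq 2t-1$, apply Lemma~\ref{lem:code} with $s=s_j$ to obtain functions $\varphi_{j,a}$, $a\in A$. For a pair $P$, let $Z_0(P)=A$ and
\[
Z_j(P)=\{a\in A:\varphi_{j,a}\text{ does not separate }P\}\qquad(1\leq j\leq 2t-1).
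\]
Then $|Z_j(P)|\leq s_j$ for all $j$, including $j=0$.

For $i\in[K^2]$, let $Z_j(P,i)$ consist of those members of $Z_j(P)$ which have an entry equal to $i$. Each member of $A$ has $t$ entries, so
\[
\sum_{i=1}^{K^2}\ \sum_{j=0}^{2t-1}\frac{|Z_j(P,i)|}{s_j}\leq 2t^2.
\]
We may therefore choose a \emph{type} $i(P)\in[K^2]$ such that
\begin{equation}\label{eq:type}
|Z_j(P,i(P))|\leq \frac{2t^2s_j}{K^2}\qquad\text{for all }0\leq j\leq 2t-1.
\end{equation}
As $s_{2t-1}=K>2t^2$, the set $Z_{2t-1}(P,i(P))$ is empty. Define
\[
\Psi(P)=\{\varphi_{j,a}: 1\leq j\leq 2t-1,\ a\in Z_{j-1}(P,i(P))\}.
\]

By \eqref{eq:type}, each $j$ contributes at most $2t^2s_j/K\leq 2t^2K^{2t-2}$ functions to $\Psi(P)$. There are fewer than $2tK^{2t}$ functions altogether, so the number of possibilities for $\Psi(P)$ is $\exp(O(K^{2t-2}\log K))$. Moreover,
\[
\sum_{\varphi\in\Psi(P)}\log|\operatorname{Im}\varphi|\leq\sum_{j=1}^{2t-1}\frac{2t^2s_j}{K}\left(\frac{\log n}{s_j}+\log(2K^{2t})\right)=O\left(\frac{\log n}{K}+K^{2t-2}\log K\right).
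\]
This gives (i) and (ii) with $w=O(K^{2t-1})$.

For (iii), let $a=(i(P_1),\dots,i(P_t))$. Then $a\in Z_0(P_\ell)$ for every $\ell$, whereas $a\notin Z_{2t-1}(P_1)$. Let $j\geq 1$ be least such that $a\notin Z_j(P_\ell)$ for some $\ell$. Then $\varphi_{j,a}$ separates this $P_\ell$. By minimality, $a\in Z_{j-1}(P_h,i(P_h))$ for every $h\in[t]$, so $\varphi_{j,a}$ belongs to every $\Psi(P_h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Apply Lemma~\ref{lem:key} with $t=\binom p2$. The colour $\gamma(X)$ of a set $X=\{x_1<\dots<x_r\}$ records $r$ and, for each $1\leq i<j\leq r$, the set $\Psi(\{x_i,x_j\})$ together with the sequence $(\varphi(x_1),\dots,\varphi(x_r))$ for each $\varphi$ in that set. There are at most $pe^{(p+1)tw}$ colours, which is within the required bound since $2t<p^2$. If $\gamma(X)=\gamma(Y)$ and $\sigma\colon X\to Y$ is the increasing bijection, then
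\begin{equation}\label{eq:agree}
\varphi(x)=\varphi(\sigma x)\quad\text{for all }x\in X,\text{ all pairs }P\subseteq X\text{ and all }\varphi\in\Psi(P).
\end{equation}

Let $|W|\leq p$, and let $E_1$ be the set of all pairs in $W$. As long as $E_j$ is non-empty, use (iii) to choose $\psi_j\in\bigcap_{P\in E_j}\Psi(P)$ separating some member of $E_j$, and let $E_{j+1}$ consist of the members of $E_j$ which $\psi_j$ does not separate. This process ends, and by then every pair has been separated. For distinct $u,v\in W$, set
\[
\rho(u,v)=2^{-j},\qquad\text{where $j$ is least such that }\psi_j(u)\neq\psi_j(v).
\]
This is an ultrametric, because agreeing under $\psi_1,\dots,\psi_j$ is an equivalence relation for each $j$.

Suppose that $X,Y\subseteq W$ have the same colour, and let $\sigma$ be the increasing bijection. Take a pair $P\subseteq X$ whose points are at distance $\sep(X)=2^{-j}$. Then $P$ lies in each of $E_1,\dots,E_j$, so $\psi_1,\dots,\psi_j\in\Psi(P)$. By \eqref{eq:agree}, we have $\rho(x,\sigma x)<2^{-j}$ for all $x\in X$. Hence $X$ is close to $Y$.
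\end{proof}

\subsection{The proof of Theorem~\ref{thm:graphs}}

Given an ultrametric on $V(H)$, we say that a vertex $v$ \emph{confuses} two distinct edges $e,e'$ if $e\cup\{v\}$ is close to $e'\cup\{v\}$. Close sets have equal size, so $v$ then lies in both edges or in neither. We pass from a colouring of sets to a local collection in the same way as Janzer and Janzer \cite{JJ}.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:hypergraphs}]
We may assume that $H$ has at least two edges, so $p=|V(H)|\geq r+1$. Take $\gamma$ from Theorem~\ref{thm:upper} and put $f_v(e)=\gamma(e\cup\{v\})$. Give any copy of $H$ the ultrametric provided by that theorem. By assumption, some vertex $v$ of the copy confuses no two of its edges. The copy is then rainbow in $f_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Adding isolated vertices does not increase $g(n,H)$, so by Theorem~\ref{thm:JJ} we only need to treat $P_3\cup P_1$. Let its edges be $ab,bc,cd$ and $xy$. Suppose for a contradiction that, in some ultrametric, every vertex confuses two edges. Write $|uv|$ for the distance between $u$ and $v$. We shall prove that
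\begin{equation}\label{eq:goal}
|bd|<|ac|.
\end{equation}
Reversing the path then gives $|ac|<|bd|$ as well, which is absurd. We use Lemma~\ref{lem:basic}(a) throughout.

The vertex $a$ confuses two of $bc,cd,xy$. If these are $bc$ and $cd$, then the shift of $\{a,b,c\}$ moves $b$ to $d$, and \eqref{eq:goal} follows. Otherwise $a$ confuses $cz$ and $xy$ for some $z\in\{b,d\}$. Exchanging the names of $x$ and $y$ if necessary, the shift sends $c$ to $x$ and $z$ to $y$. Thus
\begin{equation}\label{eq:cx}
|cx|<|ac|=|ax|,\qquad |cx|<|az|=|ay|,\qquad |cx|<|cz|.
\end{equation}

The vertex $c$ confuses either $ab$ and $xy$, or $bc$ and $cd$. In the first case, the shift of $\{c,x,y\}$ moves $x$ or $y$ to $a$, over a distance less than $|cx|$. This contradicts \eqref{eq:cx}. So $c$ confuses $bc$ and $cd$. It follows that $|bc|=|cd|=|cz|>|cx|$, and hence $|bx|=|bc|>|cx|$.

Now both $a$ and $b$ are further from $x$ than $c$ is. Therefore $x$ cannot confuse $ab$ with an edge containing $c$, and must confuse $bc$ and $cd$. This gives $|bd|<|cx|<|ac|$, proving \eqref{eq:goal}.
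\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{The proofs of Theorems~\ref{thm:lower} and~\ref{thm:hypergraphs}}

By Lemma~\ref{lem:basic}, an ultrametric space can be built by duplicating one point at a time. Each duplication is carried out by a standard application of the Cauchy--Schwarz inequality.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $C=p^p$ and $b=1/(2^{p+1}C)$. Let $k\leq n^b$ be the number of colours and put $Q=2k^C$, so that $Q^{2^p}\leq n$ for large $n$. Call an injection \emph{good} if it satisfies \eqref{eq:good}. We show by induction on $\ell\leq p$ that every ultrametric space with $\ell$ points has at least $n^\ell Q^{1-2^{\ell-1}}$ good injections into $[n]$. This is clear for $\ell=1$.

Let $|W|=\ell+1\leq p$, take $u,v,\pi$ as in Lemma~\ref{lem:basic}, and put $W'=W\setminus\{v\}$. The number $N$ of good injections of $W'$ satisfies
\[
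N\geq n^\ell Q^{1-2^{\ell-1}}\geq Qn^{\ell-1}.
\]
Call two of them equivalent if they agree outside $u$ and, for every sequence of at least two distinct points of $W'$, the two images have the same colour. There are at most $C$ such sequences, and hence at most $n^{\ell-1}k^C=Qn^{\ell-1}/2$ classes. The number of ordered pairs $(\iota_1,\iota_2)$ of distinct equivalent good injections is therefore at least
\[
\frac{2N^2}{Qn^{\ell-1}}-N\geq\frac{N^2}{Qn^{\ell-1}}\geq n^{\ell+1}Q^{1-2^\ell}.
\]

For each such pair, extend $\iota_1$ to an injection $\iota$ of $W$ by setting $\iota(v)=\iota_2(u)$. Different pairs give different injections, so it remains to check that $\iota$ is good. If a sequence $\mathbf x$ does not contain both $u$ and $v$, then $\iota\mathbf x$ is either $\iota_1\pi\mathbf x$ or $\iota_2\pi\mathbf x$, and so $\chi(\iota\mathbf x)=\chi(\iota_1\pi\mathbf x)$. Now let $\sigma$ be a shift other than the identity, and let $\mathbf x$ list its domain. By Lemma~\ref{lem:basic} and the goodness of $\iota_1$,
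\[
\chi(\iota\mathbf x)=\chi(\iota_1\pi\mathbf x)=\chi(\iota_1\pi\sigma\mathbf x)=\chi(\iota\sigma\mathbf x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:hypergraphs}]
Fix an ultrametric on $V(H)$ in which every vertex confuses two edges. Take $b$ from Theorem~\ref{thm:lower} with $p=|V(H)|$, and let the $f_v$ be colourings with values in $[k]$, where $k\leq n^b$. Define
\[
\chi(x_1,\dots,x_r)=f_{x_1}(\{x_1,\dots,x_r\}),\qquad \chi(x_0,x_1,\dots,x_r)=f_{x_0}(\{x_1,\dots,x_r\}),
\]
and give colour $1$ to sequences of other lengths. Let $\iota$ be the injection given by Theorem~\ref{thm:lower}. If $v$ confuses $e$ and $e'$, then the shift from $e\cup\{v\}$ to $e'\cup\{v\}$ fixes $v$. Applying \eqref{eq:good} to a listing of $e\cup\{v\}$ which begins with $v$, we get $f_{\iota v}(\iota e)=f_{\iota v}(\iota e')$. So the copy $\iota(H)$ is rainbow for none of its vertices, and $g(n,H)>n^b$.
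\end{proof}

\subsection{The proof of Proposition~\ref{prop:tight}}

We apply the halving argument for dominating sets in tournaments \cite{Erd63} to a power of an auxiliary digraph. Powers are used in a similar way in \cite{AHLNVW}.

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
Let $\gamma$ be such a colouring with at most $k$ colours, where $k\geq 2$. Put $j=\lfloor p/4\rfloor$ and $s=\lfloor\frac{\log n}{2\log k}\rfloor$. It suffices to prove that $s^j\leq 2\log_2n$, so we may assume that $s\geq 1$.

For disjoint pairs $P$ and $P'=\{u,v\}$, write $P\to P'$ if $\gamma(P\cup\{u\})=\gamma(P\cup\{v\})$. In the ultrametric of any set of size at most $p$ containing both pairs, $P'$ is then strictly shorter than $P$. Consequently, this digraph has no closed walk of length between $1$ and $2j$.

Since $k^s\leq\sqrt n<n-2s$, any set of at most $s$ pairs has a common out-neighbour by the pigeonhole principle. Splitting into groups of size at most $s$ and using induction on $i$, we see that for any set of at most $s^i$ pairs, some pair can be reached from all of them by walks of length $i$.

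Let $D$ be the digraph on the $\binom n2$ pairs whose arcs correspond to walks of length $j$. It has no loops or $2$-cycles, so every non-empty set $U$ of its vertices contains a vertex with fewer than $|U|/2$ out-neighbours in $U$. Starting with $U=V(D)$, repeatedly select such a vertex and replace $U$ by its out-neighbourhood in $U$. After at most $2\log_2n$ steps $U$ is empty, so the selected vertices have no common out-neighbour in $D$. Hence $s^j<2\log_2n$.
\end{proof}

\section{Bounds for the Erd\H{o}s--Gy\'arf\'as function}\label{sec:EG}

\subsection{The proof of Theorem~\ref{thm:EG}}

Consider the following property of an edge-colouring of $K_n^{(r)}$.
\begin{itemize}
\item[$(*)$] Every set $W$ with $r\leq|W|\leq p$ contains a pair $P$ such that each edge $X$ with $P\subseteq X\subseteq W$ has a colour appearing on no other edge inside $W$.
\end{itemize}
This implies that every such $W$ spans at least $\binom{|W|-1}{r-1}$ colours. Indeed, this is trivial for $|W|=r$. For larger $W$, delete one point of $P$. The rest spans at least $\binom{|W|-2}{r-1}$ colours by induction, and the edges containing $P$ supply $\binom{|W|-2}{r-2}$ further colours.

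By Lemma~\ref{lem:basic}(b), the colouring of Theorem~\ref{thm:upper} satisfies $(*)$, which already proves Conjecture~\ref{conj:CFLS}. To get the bound in Theorem~\ref{thm:EG}, we use a cheaper colouring designed for $(*)$ alone. Each pair will hold short lists of binary coordinates. A repeated colour will pass these lists on to another pair, which has a new coordinate to add. This cannot go on for long inside a set of size $p$.

\begin{proof}[Proof of Theorem~\ref{thm:EG}]
Identify the vertices with distinct elements of $\{0,1\}^m$, where $m=\lceil\log_2n\rceil$, and order them lexicographically. For a pair $P$, let $\delta(P)$ be the first coordinate in which its elements differ. On the pairs of a non-empty set $W$, the function $\delta$ takes at most $|W|-1$ values. This follows by induction on splitting $W$ according to its first non-constant coordinate.

Let $L=p-2$ and $s=\lceil m^{1/L}\rceil$. For $1\leq j\leq L$, we define a set $A_j$, a label $\lambda_j(P)\in A_j$ for every pair $P$, and a list $D(a)\subseteq[m]$ for every $a\in A_j$. Start with $A_1=[m]$, $\lambda_1(P)=\delta(P)$ and $D(a)=\{a\}$. For $j<L$, apply Lemma~\ref{lem:code} to $A_j$ and $s$ to obtain functions $\varphi_{j,a}$, and let $Z_j(P)$ be the set of $a\in A_j$ such that $\varphi_{j,a}$ does not separate $P$. Put
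\begin{gather*}
A_{j+1}=\{(i,Z):i\in[m],\ Z\subseteq A_j,\ |Z|<s\},\\
\lambda_{j+1}(P)=(\delta(P),Z_j(P)),\qquad D((i,Z))=\{i\}\cup\bigcup_{a\in Z}D(a).
\end{gather*}
By induction, $\log|A_j|=O(s^{j-1}\log m)$, and $|D(a)|\leq s^{j-1}$ for all $a\in A_j$.

The colour of an edge $X$ records the following data for every $j\leq L$, every pair $P\subseteq X$ and every $x\in X$, indexed by $j$ and by the positions of $P$ and $x$ in the ordered set $X$:
\begin{itemize}
\item the label $\lambda_j(P)$;
\item the entries of $x$ in the coordinates belonging to $D(\lambda_j(P))$;
\item if $j<L$, the value $\varphi_{j,\lambda_j(P)}(x)$.
\end{itemize}
The logarithm of the number of colours is $O(s^{L-1}\log m+m/s)=O(m^{1-1/L}\log m)$, as required.

Suppose that $(*)$ fails for a set $W$. Then for each pair $P\subseteq W$ there are distinct edges $X,Y\subseteq W$ of the same colour with $P\subseteq X$. Let $\sigma\colon X\to Y$ be the increasing bijection, choose $x\in X$ with $\sigma x\neq x$, and set $P^+=\{x,\sigma x\}$. The definition of the colouring gives
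\begin{equation}\label{eq:pass}
\delta(P^+)\notin D(\lambda_j(P))\quad(j\leq L),\qquad\qquad \lambda_j(P)\in Z_j(P^+)\quad(j<L).
\end{equation}
Take any pair $P_1\subseteq W$, and define $P_{j+1}=P_j^+$. By the second part of \eqref{eq:pass} and induction, $D(\lambda_j(P_j))$ contains $\delta(P_1),\dots,\delta(P_j)$ for every $j\leq L$. The first part now shows that
\begin{equation}\label{eq:distinct}
\delta(P_1),\dots,\delta(P_{p-1})\text{ are distinct.}
\end{equation}
Hence $|W|=p$, and $\delta$ takes exactly $p-1$ values on $W$.

Let $\delta_0$ be the least of these values, and split $W$ into $W_0$ and $W_1$ according to coordinate $\delta_0$. No value of $\delta$ occurs both inside $W_0$ and inside $W_1$, as otherwise there would be at most $p-2$ values in total.

We claim that $\delta(P^+)\neq\delta_0$ for every $P$. Suppose not. In the notation above, $x$ and $\sigma x$ then lie in different parts. Take $y\in X\setminus\{x\}$. As the colour records $\lambda_1$, we have $\delta(\{x,y\})=\delta(\{\sigma x,\sigma y\})$. If this value exceeds $\delta_0$, then it occurs inside both parts, which is impossible. If it equals $\delta_0$, then $x$ and $\sigma y$ lie in one part, while $y$ and $\sigma x$ lie in the other. Since all of $W_0$ precedes all of $W_1$, this contradicts the fact that $\sigma$ is increasing. The claim follows.

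Finally, since $p\geq 3$, we can choose $P_1$ inside one of the two parts. Then none of the values in \eqref{eq:distinct} is $\delta_0$, so $\delta$ takes at least $p$ values on $W$. This contradiction proves $(*)$.
\end{proof}

\subsection{A chromatic number version}

Conlon, Fox, Lee and Sudakov \cite{CFLSb} also introduced $f_\chi(n,p,q)$, the least number of colours in an edge-colouring of $K_n$ in which the union of any $q-1$ colour classes has chromatic number less than $p$. They proved that $f_\chi(n,4,3)$ is subpolynomial. Since $f_\chi(n,p,p)\geq f_2(n,p,p)$ is polynomial, the next result gives the exact threshold for every $p$.

\begin{theorem}
For every fixed $p\geq 3$, we have $f_\chi(n,p,p-1)=n^{o(1)}$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:key} with $t=p$. Let the colour of an edge $uv$ record $\Psi(\{u,v\})$ and the set $\{\varphi(u),\varphi(v)\}$ for each $\varphi$ in it. We show by induction on $q\leq t$ that any subgraph $G$ with at most $q$ edge colours has chromatic number at most $q+1$.

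We may assume that $G$ is connected and has an edge. Applying (iii) to one edge of each colour, we find a function $\varphi$ which takes $h\geq 2$ values on $V(G)$, such that the colour of any edge $uv$ of $G$ determines $\{\varphi(u),\varphi(v)\}$. Thus each colour appears only inside one fibre of $\varphi$, or only between two particular fibres. By connectedness, at least $h-1$ colours are of the second kind. So if $q_1,\dots,q_h$ colours appear inside the respective fibres, then $\sum_iq_i\leq q-h+1<q$. By induction, the chromatic number of $G$ is at most $\sum_i(q_i+1)\leq q+1$.
\end{proof}

\subsection{Connections to graph codes}

In his work on graph codes, Alon \cite{Alon} asked for the least number $r_H(n)$ of colours in an edge-colouring of $K_n$ in which every copy of a graph $H$ meets some colour class in an odd number of edges. Versteegen \cite{Ver} showed that $r_H(n)$ is polynomial if $H$ has an \emph{even decomposition}. This means that $H$ can be reduced to nothing by repeatedly deleting an independent set which sends an even number of edges to the remaining vertices.

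Subpolynomial bounds were found for several small cliques (see \cite{GXZ,Yip,LYY}), and one has very recently been announced for all cliques \cite{Odd}. We claim no novelty for that case, and have not compared our method with that of \cite{Odd}. Theorem~\ref{thm:upper} gives the converse of Versteegen's theorem for arbitrary graphs.

\begin{theorem}
If a graph $H$ has no even decomposition, then $r_H(n)=n^{o(1)}$.
\end{theorem}

\begin{proof}
Use the colouring of Theorem~\ref{thm:upper} with $p\geq|V(H)|$. If a copy of $H$ meets every colour class evenly, then $V(H)$ has an ultrametric in which every closeness class of pairs contains an even number of edges. We show by induction on $|V(H)|$ that any graph with such an ultrametric has an even decomposition. This is trivial for a single vertex.

Take $u,v,\pi$ as in Lemma~\ref{lem:basic}. The pair $uv$ is alone in its class, so it is not an edge. Form $H'$ by deleting $v$ and replacing the neighbourhood of $u$ by $N(u)\triangle N(v)$. Then $E(H')$ is the image of $E(H)$ under $\pi$, with multiplicities reduced modulo $2$. By Lemma~\ref{lem:basic}(c), $\pi$ maps each class other than that of $uv$ into a single class. So $H'$ satisfies the induction hypothesis, and has an even decomposition. After refining it, we may assume that each step deletes either one vertex of even degree or two non-adjacent vertices of odd degree, degrees being taken in the current graph.

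Perform the same steps in $H$ until it is the turn of $u$. Up to that point, the degree of each vertex other than $u,v$ has the same parity in both graphs, and the degree of $u$ in $H'$ has the parity of $\deg u+\deg v$ in $H$. If $u$ is deleted from $H'$ on its own, delete $\{u,v\}$ from $H$. If it is deleted along with $x$, then in $H$ the vertex $x$ is adjacent to neither or both of $u,v$. In the first case, delete $\{u,v,x\}$. In the second, exactly one of $u,v$ has even degree. Delete that one, then $x$, and then the other; each has even degree when it is deleted. The two remaining graphs now coincide, so the decomposition can be completed.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

Our results separate polynomial from subpolynomial growth, but they do not determine the order of growth on either side. Even for Theorem~\ref{thm:upper} there is a gap: the best exponent of $\log n$ lies between $1-1/\lfloor p/4\rfloor$ and $1-1/p^2$. Proposition~\ref{prop:tight} gives no lower bound for the Erd\H{o}s--Gy\'arf\'as function itself, and it would be interesting to know whether the exponent in Theorem~\ref{thm:EG} must also tend to $1$.

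Conlon, Fox, Lee and Sudakov \cite{CFLSb} suggested that $f_r(n,p,q)$ has further jumps, at logarithmic and iterated logarithmic scales, when $q=\binom{p-i}{r-i}$ and $2\leq i<r$. Theorem~\ref{thm:EG} concerns only $i=1$.

Finally, we have not resolved Problem~\ref{prob:KW}. Theorems~\ref{thm:upper} and~\ref{thm:lower} apply to configurations of bounded size, whereas that problem involves vectors of arbitrary weight.

\end{document}
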